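\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbf S^{d-1}}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\E}{\mathsf E}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Om}{\Omega}
\newcommand{\Ome}{\Omega_{\mathrm{ev}}}
\newcommand{\Omo}{\Omega_{\mathrm{od}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Rough singular integrals beyond $L\log L$]{Rough singular integrals beyond $L\log L$: noncommutative weak type $(1,1)$ bounds and counterexamples for integrable kernels}
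\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak type $(1,1)$ inequality for noncommutative rough singular integrals on $\R^d$, $d\ge2$, for a class of kernels strictly larger than $L\log L$. We also show that the natural limiting statements are false, already for scalar functions. For $d\ge4$ there is an odd integrable kernel for which neither the singular integral nor the maximal operator is of weak type $(1,1)$. This answers a question of Stein in these dimensions. For $d\geq5$ the kernel can be taken in the Hardy space $H^1$ of the sphere.
\end{abstract}

\maketitle

\section{Introduction}

The weak type $(1,1)$ theory of Calder\'on--Zygmund operators on operator-valued functions was developed by Parcet \cite{Par09} for kernels with Lipschitz regularity. This hypothesis was relaxed to an integral regularity condition in \cite{CCP22,HLX23}. For homogeneous kernels with no regularity, the scalar models are the theorems of Christ and Rubio de Francia \cite{CR88} and Seeger \cite{See96}, in which the angular part $\Om$ of the kernel lies in $L\log L$.

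After treating the rough maximal operator in \cite{Lai24}, Lai \cite{Lai26} proved a noncommutative version of Seeger's theorem for $\Om\in L(\log L)^{5/2}$. Cao, Li and Wu \cite{CLW26} and Hong, Wang, Wang and Xu \cite{HWWX26} then reached $L\log L$, and Cao and Li \cite{CL26} handled maximal truncations under the same condition. To our knowledge, no weaker condition on $\Om$ has been treated in the noncommutative setting.

For general kernels of mean zero, $L\log L$ is the best Orlicz condition, even if $L_2$ boundedness is assumed \cite{Bho24}. The $L_p$ theory nevertheless suggests two larger classes. For $1<p<\infty$, the odd part of $\Om$ only needs to be integrable \cite{CZ56}, and $\Om\in H^1(\Sp)$ is also sufficient \cite{Con79,RW79}. Whether either condition suffices at $p=1$ has been open even for scalar functions; see \cite{GS99,Stf01}. The same is true of Stein's question \cite{Ste93} whether
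\[
M_\Om f(x)=\sup_{R>0}R^{-d}\int_{|y|<R}|\Om(y/|y|)f(x-y)|\,dy
\]
is of weak type $(1,1)$ for every $\Om\in L^1(\Sp)$. Chen and Ji \cite{CJ26} give the history of this question and a recent partial result. Here we extend the noncommutative theorem beyond $L\log L$, and we answer all three questions negatively in higher dimensions.

Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Put $\A=L_\infty(\R^d)\bar\otimes\M$, $d\geq 2$, with trace $\varphi(f)=\int\tau(f(x))\,dx$. For $\Om\in L^1(\Sp)$ with $\int\Om\,d\sigma=0$, let
\[
T_\Om f(x)=\mathrm{p.v.}\int_{\R^d}\frac{\Om(y/|y|)}{|y|^d}f(x-y)\,dy .
\]
We write $\Ome$ and $\Omo$ for the even and odd parts of $\Om$. For $A\in GL_d(\R)$ set
\[
P_A(\theta)=|\det A|\,|A\theta|^{-d},\qquad\theta\in\Sp .
\]
These functions are even, and each has integral $\sigma(\Sp)$. For $0<r\le1$, an \emph{$r$-weight} is a finite or countable sum
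\[
w=\sum_ic_iP_{A_i},\qquad c_i>0,\qquad\sum_ic_i^{\,r}\le1 .
\]

\begin{theorem}\label{t:pos}
Let $0<r<1$ and let $w$ be an $r$-weight. Suppose that $\Om$ has mean zero and that
\[
\CC_{\Om,w}:=1+\int_{\Sp}|\Ome|\log(e+|\Ome|)\,d\sigma+\int_{\Sp}|\Omo|\log\Big(e+\frac{|\Omo|}{w}\Big)d\sigma<\infty .
\]
Then $T_\Om$ extends from $L_1(\A)\cap L_2(\A)$ to $L_1(\A)$, and for all $\lambda>0$
\[
\lambda\,\varphi\big(\chi_{(\lambda,\infty)}(|T_\Om f|)\big)\le\frac{C_d}{1-r}\,\CC_{\Om,w}\|f\|_{L_1(\A)} .
\]
\end{theorem}

\begin{remark}
The choice $w=1$ gives the $L\log L$ theorem of \cite{CLW26,HWWX26} for $T_\Om$. Other weights give more. If $I$ is a cap with center $\theta_0$ and radius $\varrho$, let $A$ fix $\theta_0$ and dilate $\theta_0^\perp$ by $1/\varrho$. Then
\begin{equation}\label{e:cap}
\chi_I/\sigma(I)\le C_dP_A .
\end{equation}
Hence, for every $\eps>0$, the theorem covers all odd kernels with
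\[
|\Om(\theta)|\le\varrho^{1-d}\big(\log(e/\varrho)\big)^{-1-\eps},\qquad\varrho=\min|\theta\pm\theta_0| .
\]
This majorant is not in $L(\log L)^\eps$. The theorem also covers $\sum_i2^{-i}(\chi_{I_i}-\chi_{-I_i})/\sigma(I_i)$ for arbitrary caps $I_i$. So no Orlicz space smaller than $L^1$ contains all admissible kernels. For the scalar operator $M_\Om$, related conditions involving sums of caps appear in \cite{Fef78,CJ26}.
\end{remark}

The statement one would most like is Theorem \ref{t:pos} with $r=1$, which would cover every odd integrable kernel. Indeed, cover $\{|\Om|>2^k\}$, $k\ge0$, by caps of total measure at most $C\sigma\{|\Om|>2^k\}+4^{-k}$. By \eqref{e:cap}, every $\Om\in L^1$ is then dominated by a multiple of a $1$-weight. Our second theorem shows that this endpoint statement is false for $d\geq 4$.

\begin{theorem}\label{t:neg}
Let $d\ge4$. Let $\Phi$ be a Young function with $\Phi(u)=o(u\log\log u)$ as $u\to\infty$, for example $\Phi(u)=u$. There is an odd $\Om\in L^\Phi(\Sp)$ such that neither $T_\Om$ nor $M_\Om$ is of weak type $(1,1)$ on scalar functions. If $d\ge5$, one can require in addition that $\Om\in H^1(\Sp)$.
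\end{theorem}

\begin{remark}
Both operators in Theorem \ref{t:neg} are bounded on $L_p(\R^d)$ for all $1<p<\infty$. We do not settle the three questions for $d=2,3$, the $H^1$ question for $d=4$, or the case of odd kernels in Orlicz classes between $L\log\log L$ and $L\log L$.
\end{remark}

To prove Theorem \ref{t:pos} we split $\Omo$ according to the terms of $w$. Each piece gets its own linear change of variables and its own Calder\'on--Zygmund decomposition, at a height proportional to $1/c_i$. The use of different heights comes from the summation lemma of Stein and Weiss \cite{SW69}. Applying that lemma directly to the $L\log L$ theorem would multiply the $L\log L$ norm of the $i$-th piece by $\log(1/c_i)$. We need these two losses to add. This is achieved by Proposition \ref{p:key}, which makes the $L_2$ error arbitrarily small at a logarithmic cost in $L_1$. We prove it in full. Its ingredients are Seeger's microlocal decomposition, the $TT^*$ argument of \cite{Lai26}, and the grouping of off-diagonal terms from \cite{CLW26,HWWX26}.

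For Theorem \ref{t:neg} we test on functions concentrated near an affine subspace. This leads to convolutions with dilates of a fixed function, a model of the kind studied by Sj\"ogren and Soria \cite{SS96}. We need independent random vectors $X,\Theta$ such that $X+t\Theta$ becomes more concentrated as $t$ grows. As in the classical constructions of Besicovitch sets (see for example \cite{Kei99}), each spatial scale handles one short interval of parameters $t$.

At the $i$-th scale we add to $X$ a generalized arithmetic progression with $V$ elements, and to $\Theta$ its dilate by $1/t_i$. When $|t/t_i-1|\le\Delta$, the $V^2$ sums collapse to $O(V)$ points at resolution $\Delta$. Covering a dyadic interval of $t$ takes $1/\Delta$ scales, and each scale adds to the $L^2$ norm of the density for every $t$. In $\R^n$ there is room for $V^2$ points when $\Delta=V^{-2/n}$. So the gain $V$ exceeds the cost $1/\Delta$ when $n\ge3$, which explains the restriction $d\geq4$.

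\subsection*{Outline of the paper}
Section \ref{s:pre} collects standard facts. Section \ref{s:pos} derives Theorem \ref{t:pos} from Proposition \ref{p:key}, which is proved in Section \ref{s:key}. Section \ref{s:neg} derives Theorem \ref{t:neg} from Proposition \ref{p:sum}, which is proved in Section \ref{s:sum}. The last two sections use no noncommutative analysis and can be read on their own.

\section{Preliminaries}\label{s:pre}

We write $a\lc b$ if $a\le Cb$, where $C$ depends only on $d$ unless stated otherwise.

\subsection{Noncommutative $L_p$ spaces}
The norm of $L_p(\A)$ or $L_p(\M)$ is written $\|\cdot\|_p$, and $\varphi(|h|>\lambda)$ means $\varphi(\chi_{(\lambda,\infty)}(|h|))$. We use the inequalities of H\"older and Chebyshev, Plancherel's theorem for $L_2(\M)$-valued functions, and the estimate
\[
\varphi(|h_1+h_2|>\lambda_1+\lambda_2)\le\varphi(|h_1|>\lambda_1)+\varphi(|h_2|>\lambda_2),\qquad\lambda_1,\lambda_2\ge0 ;
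\]
see \cite{FK86}. In particular $\rk h:=\varphi(|h|>0)$ is subadditive, and $\rk(h-\zeta h\zeta)\le2\varphi(1-\zeta)$ for every projection $\zeta$.

We need a case of the column H\"older inequality \cite[Proposition 1.1]{Mei07}. On any measure space, let $k$ be a scalar function, $F$ a positive $\M$-valued function, and $p,p'$ projection-valued functions. Then
\begin{equation}\label{e:holder}
\Big\|\int k\,pFp'\Big\|_\alpha^2\le\Big\|\int|k|\,pFp\Big\|_\infty\Big\|\int|k|\,p'Fp'\Big\|_{\alpha/2},\qquad\alpha\in\{2,\infty\}.
\end{equation}

For $\Lambda>0$ we give $L_1(\A)+L_2(\A)$ the norm
\[
\|h\|_{(\Lambda)}=\inf\big\{\|B\|_1+\Lambda^{-1/2}\|G\|_2:\ h=B+G\big\}.
\]
By Chebyshev's inequality, for $a>0$,
\begin{equation}\label{e:cheb}
\|h\|_{(\Lambda)}\le a\quad\Longrightarrow\quad\varphi(|h|>a\Lambda)\lc\Lambda^{-1}.
\end{equation}
Splitting $h$ by the spectral projections of $|h|$ at height $\Lambda^{1/p}\|h\|_p$ gives
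\begin{equation}\label{e:Lp}
\|h\|_{(\Lambda)}\le2\Lambda^{1/p-1}\|h\|_p,\qquad1\le p\le2 .
\end{equation}

\subsection{Strong type estimates}
Fix $\phi\in C_c^\infty((1/4,1))$ with $\sum_{j\in\Z}\phi(2^{-j}t)=1$ for $t>0$. Put
\[
K_j(x)=K_j^\Om(x)=\phi(2^{-j}|x|)\,\Om(x/|x|)\,|x|^{-d}.
\]
Then $\|K_j\|_1\lc\|\Om\|_1$, and
\begin{equation}\label{e:FT}
\widehat{K_j}(\xi)=\int_{\Sp}\Om(\theta)\,\psi(2^j\langle\theta,\xi\rangle)\,d\sigma(\theta),
\end{equation}
where $\psi(u)=\int e^{-itu}\phi(t)\,dt/t$ is a Schwartz function. If $\Om\in L\log L$ has mean zero, then $\sum_{|j|\le J}K_j*h\to T_\Om h$ in $L_2(\A)$ for $h\in L_2(\A)$, and
\begin{equation}\label{e:L2}
\|T_\Om h\|_2\lc\Big(1+\int|\Om|\log(e+|\Om|)\,d\sigma\Big)\|h\|_2 .
\end{equation}
This follows from the scalar case \cite{CZ56}, since $L_2(\M)$ is a Hilbert space.

If $\Om\in L^1$ is odd, then $T_\Om=\frac12\int\Om(\theta)H_\theta\,d\sigma(\theta)$, where $H_\theta h(x)=\mathrm{p.v.}\int h(x-t\theta)\,dt/t$. The Hilbert transform has norm $O(1/(p-1))$ on $L_p(\R;L_p(\M))$ for $1<p\le2$ \cite[Theorem A]{Par09}. Hence, for odd $\Om$,
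\begin{equation}\label{e:rot}
\|T_\Om h\|_p\lc(p-1)^{-1}\|\Om\|_1\|h\|_p,\qquad1<p\le2 .
\end{equation}

\subsection{Linear changes of variables}
The map $\theta\mapsto A\theta/|A\theta|$ carries $P_A\,d\sigma$ to $d\sigma$. To see this, compute $\int u(Ax/|Ax|)e^{-|Ax|}|\det A|\,dx$ in polar coordinates before and after substituting $y=Ax$. Define $\Om^A$ by $\Om(\theta)=P_A(\theta)\,\Om^A(A\theta/|A\theta|)$. Then for every Borel function $\Psi\geq0$,
\begin{equation}\label{e:aff1}
\int|\Om^A|\,\Psi(|\Om^A|)\,d\sigma=\int|\Om|\,\Psi(|\Om|/P_A)\,d\sigma .
\end{equation}
If $\Om$ is odd, so is $\Om^A$. Since $H_\theta(h\circ A)=(H_{A\theta/|A\theta|}h)\circ A$, we then have
\begin{equation}\label{e:aff2}
T_\Om(h\circ A)=(T_{\Om^A}h)\circ A .
\end{equation}

\section{Proof of Theorem \ref{t:pos}}\label{s:pos}

\subsection{Noncommutative Calder\'on--Zygmund decomposition}
Let $\Q_k$ be the set of dyadic cubes of side $2^k$, so that large $k$ means coarse scale. Let $\E_k$ be the associated conditional expectation, $\A_k=\E_k\A$, and $f_k=\E_kf$. A \emph{positive step function} is a finite sum $\sum x_Q\chi_Q$ over dyadic cubes, with $0\le x_Q\in\M\cap L_1(\M)$.

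Fix such a function $f$ and a height $\lambda>0$. We recall Cuculescu's construction \cite{Cuc71,Par09}. For large $k$ we have $f_k\le\lambda$, and we put $q_k=1$. Going down in $k$, set
\[
p_k=\chi_{(\lambda,\infty)}(q_{k+1}f_kq_{k+1}),\qquad q_k=q_{k+1}-p_k .
\]
Then $p_k$ and $q_k$ are projections in $\A_k$, and the $p_k$ are mutually orthogonal. Only finitely many $p_k$ are nonzero, so $q_k$ equals a fixed projection $q$ for all sufficiently negative $k$. The definition and the inequality $f_k\le2^df_{k+1}$ give
\begin{equation}\label{e:cuc}
\begin{gathered}
q_kf_kp_k=0,\qquad\lambda p_k\le p_kf_kp_k,\\
q_kf_kq_k\le\lambda q_k,\qquad q_{k+1}f_kq_{k+1}\le2^d\lambda q_{k+1}.
\end{gathered}
\end{equation}
Write $p_k=\sum_{Q\in\Q_k}p_Q\chi_Q$. As in \cite{Par09,CCP22}, put
\[
g=qfq+\sum_kp_kf_kp_k,\qquad\zeta=1-\bigvee_Qp_Q\chi_{3Q}.
\]
From \eqref{e:cuc} and $\sum_k\varphi(p_kf)\le\|f\|_1$ we obtain
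\begin{equation}\label{e:g}
0\le g\le2^d\lambda,\qquad\|g\|_1\le\|f\|_1,\qquad\varphi(1-\zeta)\le3^d\lambda^{-1}\|f\|_1 .
\end{equation}

\begin{proposition}\label{p:key}
Let $\Om\in L\log L$ have mean zero, and let $\delta>0$. Then $\zeta\,T_\Om(f-g)\,\zeta=\zeta(B+G)\zeta$, where
\[
\|B\|_1\lc\|f\|_1\int|\Om|\log\Big(e+\frac{|\Om|}\delta\Big)d\sigma,\qquad\|G\|_2\lc\delta\,(\lambda\|f\|_1)^{1/2}.
\]
\end{proposition}

The proof is given in Section \ref{s:key}.

\subsection{Estimates for a single piece}

\begin{lemma}\label{l:piece}
Let $0\le f\in L_1(\A)\cap L_2(\A)$ with $\|f\|_1\le1$, and let $\Lambda>0$.

\emph{(i)} If $\Om\in L\log L$ has mean zero, then $T_\Om f=E+H$ with $\rk E\lc1/\Lambda$ and
\[
\|H\|_{(\Lambda)}\lc1+\int|\Om|\log(e+|\Om|)\,d\sigma .
\]

\emph{(ii)} If $\Om\in L\log L$ is odd, $A\in GL_d(\R)$ and $0<c\le1$, then $T_\Om f=E+H$ with $\rk E\lc c/\Lambda$ and
\[
\|H\|_{(\Lambda)}\lc c+\int|\Om|\log\Big(e+\frac{|\Om|}{cP_A}\Big)d\sigma+\|\Om\|_1\log\frac1c .
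\]
\end{lemma}

\begin{proof}
We begin with (ii). Scalar multiples of $A$ give the same $P_A$, so we may assume $|\det A|=1$. Then $h\mapsto h\circ A$ is a trace preserving automorphism of $\A$. By \eqref{e:aff1} and \eqref{e:aff2}, it suffices to treat the case where $A$ is the identity.

We may also assume that $f$ is a positive step function. Indeed, $f$ is an $L_2$ limit of positive step functions $f'$ with $\|f'\|_1\le1$. The error $T_\Om(f-f')$ can be included in $H$ once its $(\Lambda)$-norm is below $c$.

Apply Proposition \ref{p:key} with $\lambda=\Lambda/c$ and $\delta=c^{3/2}$, and set
\[
E=T_\Om(f-g)-\zeta\,T_\Om(f-g)\,\zeta,\qquad H=T_\Om g+\zeta(B+G)\zeta .
\]
Then $\rk E\lc c/\Lambda$ by \eqref{e:g}. Also $\Lambda^{-1/2}\|G\|_2\lc c$, and
\[
\|B\|_1\lc\int|\Om|\log(e+|\Om|/c)\,d\sigma+\|\Om\|_1\log(1/c).
\]
Define $p\in(1,2]$ by $1-1/p=1/(2+\log(1/c))$. By \eqref{e:g},
\[
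\|g\|_p\le(2^d\Lambda/c)^{1-1/p}\lc\Lambda^{1-1/p}.
\]
So \eqref{e:Lp} and \eqref{e:rot} give $\|T_\Om g\|_{(\Lambda)}\lc\|\Om\|_1(1+\log(1/c))$. This proves (ii).

For (i), make the same reduction to step functions, take $\lambda=\Lambda$ and $\delta=1$, and define $E,H$ as above. Estimate $T_\Om g$ by \eqref{e:L2}, using $\|g\|_2\lc\Lambda^{1/2}$.
\end{proof}

\subsection{Summation of the pieces}
By linearity and density it suffices to consider $f$ as in Lemma \ref{l:piece}. Let $w=\sum_{i\geq1}c_iP_{A_i}$, and put
\[
u=|\Omo|/w,\qquad\Om_i=\Omo\,c_iP_{A_i}/w .
\]
Each $\Om_i$ is odd, $\sum_i|\Om_i|=|\Omo|$, and $|\Om_i|/(c_iP_{A_i})=u$. Since $P_{A_i}$ is bounded, $\Om_i\in L\log L$.

Use Young's inequality $uv\le u\log(e+u)+e^v$ with $v=(1-r)\log(1/c_i)$, and integrate against $c_iP_{A_i}\,d\sigma$. This gives
\begin{equation}\label{e:young}
(1-r)\|\Om_i\|_1\log\frac1{c_i}\le\int|\Om_i|\log(e+u)\,d\sigma+\sigma(\Sp)\,c_i^{\,r}.
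\end{equation}
Let $\Om^{(n)}=\Ome+\sum_{i\le n}\Om_i$. Apply Lemma \ref{l:piece}(i) to $\Ome$, and Lemma \ref{l:piece}(ii) to each triple $\Om_i,A_i,c_i$. By \eqref{e:young} and $\sum c_i\le\sum c_i^{\,r}\le1$, we get $T_{\Om^{(n)}}f=E+H$ with
\[
\rk E\lc\Lambda^{-1},\qquad\|H\|_{(\Lambda)}\le a:=C_d(1-r)^{-1}\CC_{\Om,w}.
\]
Thus $\varphi(|T_{\Om^{(n)}}f|>a\Lambda)\lc\Lambda^{-1}$ by \eqref{e:cheb}. By \eqref{e:rot}, $T_{\Om^{(n)}}f\to T_\Om f$ in $L_2(\A)$. Hence $\varphi(|T_\Om f|>2a\Lambda)\lc\Lambda^{-1}$ for every $\Lambda>0$, which is Theorem \ref{t:pos}. \qed

\section{Proof of Proposition \ref{p:key}}\label{s:key}

\subsection{Decomposition of the bad function}
If $|x-y|<2^j$ and $y\in Q\in\Q_k$ with $k\ge j$, then $x\in3Q$, so $\zeta(x)p_k(y)=0$. Since $1-q_j=\sum_{k\ge j}p_k$, it follows that
\begin{equation}\label{e:loc}
\zeta\,\big(K_j*(f-g)\big)\,\zeta=\zeta\,\big(K_j*(q_j(f-g)q_j)\big)\,\zeta .
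\end{equation}
For $j\in\Z$ and $s\ge1$, abbreviate
\[
\ell=j-s,\qquad\pi=q_j-q_\ell=\sum_{\ell\le k<j}p_k,\qquad\pi'=\pi-p_\ell .
\]
Then $\pi\in\A_\ell$ and $\pi'\in\A_{\ell+1}$. Define
\begin{align*}
a_{j,s}&=\pi f\pi+q_\ell f_\ell\pi+\pi f_\ell q_\ell-\sum_{\ell\le k<j}p_kf_kp_k,\\
b_{j,s}&=\pi(f-f_\ell)\pi-\pi'(f-f_\ell)\pi',\\
h_{j,s}&=q_{\ell+1}(f_\ell-f_{\ell+1})\pi'+\pi'(f_\ell-f_{\ell+1})q_{\ell+1}.
\end{align*}
Note that $\E_\ell b_{j,s}=0$ and $\E_{\ell+1}h_{j,s}=0$. For fixed $s$, all three functions vanish for all but finitely many $j$. The next lemma is a variant of \cite[Lemma 2.2]{HWWX26}; see also \cite{CLW26}.

\begin{lemma}\label{l:dec}
For every $n\ge1$,
\begin{equation}\label{e:dec}
q_j(f-g)q_j=a_{j,n}+\sum_{s>n}(b_{j,s}+h_{j,s}).
\end{equation}
Moreover, for every $s\ge1$,
\begin{equation}\label{e:size}
\sum_j\big(\|a_{j,s}\|_1+\|b_{j,s}\|_1+\lambda^{-1}\|h_{j,s}\|_2^2\big)\lc s\|f\|_1 .
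\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:cuc}, $q_\ell f_\ell\pi=q_{\ell+1}f_\ell\pi'-p_\ell f_\ell\pi'$. So for $s\geq2$,
\begin{align*}
a_{j,s}-a_{j,s-1}&=\pi f\pi-\pi'f\pi'-(p_\ell f_\ell\pi'+\pi'f_\ell p_\ell+p_\ell f_\ell p_\ell)+h_{j,s}\\
&=b_{j,s}+h_{j,s}.
\end{align*}
For large $s$ we have $f_\ell=f$ and $q_\ell=q$, and then $a_{j,s}=q_j(f-g)q_j$. This proves \eqref{e:dec}.

By \eqref{e:cuc}, $\lambda\varphi(\pi)\le\varphi(\pi f)$. Hence
\[
\|q_\ell f_\ell\pi\|_1\le\|q_\ell f_\ell^{1/2}\|_\infty\|f_\ell^{1/2}\pi\|_2\|\pi\|_2\le\big(\lambda\varphi(\pi f)\varphi(\pi)\big)^{1/2}\le\varphi(\pi f),
\]
and the same holds for the adjoint. Up to sign, the other two terms of $a_{j,s}$ and the four terms of $b_{j,s}$ are positive, with trace at most $\varphi(\pi f)$. For $k\in\{\ell,\ell+1\}$,
\[
\|q_{\ell+1}f_k\pi'\|_2^2\le\|q_{\ell+1}f_kq_{\ell+1}\|_\infty\,\varphi(\pi'f_k)\le2^d\lambda\varphi(\pi f).
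\]
Finally, each $p_k$ occurs in $\pi$ for exactly $s$ values of $j$. So $\sum_j\varphi(\pi f)\le s\|f\|_1$, and \eqref{e:size} follows.
\end{proof}

In the next two lemmas $\Om$ is bounded and need not have mean zero. The sums in $j$ may run over any subset of $\Z$.

\subsection{Estimates for the martingale differences}

\begin{lemma}\label{l:h}
We have $\big\|\sum_jK_j*h_{j,s}\big\|_2^2\lc s2^{-s}\|\Om\|_\infty^2\lambda\|f\|_1$.
\end{lemma}

\begin{proof}
By \eqref{e:FT}, $|\widehat{K_j}(\xi)|\lc\|\Om\|_\infty\min\{1,(2^j|\xi|)^{-1}\}$. Therefore
\[
\sum_j2^j|\xi|\,|\widehat{K_j}(\xi)|^2\lc\|\Om\|_\infty^2 .
\]
Since $\E_{j-s+1}h_{j,s}=0$, the Poincar\'e inequality on dyadic cubes gives $|\langle h_{j,s},u\rangle|\lc2^{j-s}\|h_{j,s}\|_2\|\nabla u\|_2$ for smooth $u$. By duality,
\[
\big\||\xi|^{-1}\widehat{h_{j,s}}\big\|_2\lc2^{j-s}\|h_{j,s}\|_2 .
\]
Now use Plancherel's theorem and the Cauchy--Schwarz inequality, first in $j$ and then in $\xi$:
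\[
\Big\|\sum_jK_j*h_{j,s}\Big\|_2^2\lc\|\Om\|_\infty^2\sum_j\int\frac{\|\widehat{h_{j,s}}(\xi)\|_{2}^2}{2^j|\xi|}\,d\xi\lc2^{-s}\|\Om\|_\infty^2\sum_j\|h_{j,s}\|_2^2 .
\]
The lemma follows from \eqref{e:size}.
\end{proof}

\subsection{Microlocal estimates}

\begin{lemma}\label{l:b}
Let $\eta=2^{-s/(d+4)}$. Then $\sum_jK_j*b_{j,s}=B_s+G_s$, where
\[
\|B_s\|_1\lc s\eta^2\|\Om\|_1\|f\|_1,\qquad\|G_s\|_2^2\lc s^3\eta\,\|\Om\|_\infty^2\lambda\|f\|_1 .
\]
\end{lemma}

\begin{proof}
We follow \cite{See96} and, for the $L_2$ estimate, \cite{Lai26}. Take a maximal $\eta$-separated set $\{\theta_v\}\subset\Sp$. Partition the sphere into Borel sets $S_v\subset\{|\theta-\theta_v|\le\eta\}$, and let $K_j^v$ be the kernel formed with $\Om\chi_{S_v}$. Choose a smooth function $0\le\Psi\le1$ that equals $1$ on $[-2,2]$ and is supported in $[-4,4]$. Let $\Pi_v$ be the Fourier multiplier with symbol $\Psi_v(\xi)=\Psi(\eta^{-1}\langle\theta_v,\xi/|\xi|\rangle)$. Put
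\[
B_s=\sum_{v,j}(I-\Pi_v)(K_j^v*b_{j,s}),\qquad G_s=\sum_{v,j}\Pi_v(K_j^v*b_{j,s}).
\]

\emph{The $L_1$ estimate.} By \eqref{e:size}, it suffices to prove
\begin{equation}\label{e:L1}
\|(I-\Pi_v)(K_j^v*b_{j,s})\|_1\lc\eta^2\|\Om\chi_{S_v}\|_1\|b_{j,s}\|_1 .
\end{equation}
After a dilation we may take $j=0$. For $\theta\in S_v$ and $l\in\Z$, let $k_{l,\theta}$ be the inverse Fourier transform of
\[
\phi(2^{-l}|\xi|)\,(1-\Psi_v(\xi))\,\psi(\langle\theta,\xi\rangle).
\]
We use Bernstein's inequality $\|k\|_1\lc\sum_{|\alpha|\le d}\|\partial^\alpha\widehat k\|_2$. The last factor above is the Fourier transform of a measure of bounded mass. After rescaling by $2^l$, the product of the first two has derivatives of order at most $d$ bounded by $C\eta^{-d}$. Hence $\|k_{l,\theta}\|_1\lc\eta^{-d}$, and the frequency localization gives $\|\nabla k_{l,\theta}\|_1\lc2^l\eta^{-d}$. Since $\E_{-s}b_{0,s}=0$,
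\[
\|k_{l,\theta}*b_{0,s}\|_1\lc2^{l-s}\eta^{-d}\|b_{0,s}\|_1 .
\]
If $2^l\ge\eta^{-2}$, the first two factors have bounded derivatives in $\xi$. On their common support, $|\langle\theta,\xi\rangle|\ge\eta|\xi|\gtrsim2^{l/2}$. As $\psi$ is a Schwartz function, Bernstein's inequality then gives $\|k_{l,\theta}\|_1\lc2^{-l}$. Altogether,
\[
\sum_l\|k_{l,\theta}*b_{0,s}\|_1\lc(2^{-s}\eta^{-d-2}+\eta^2)\|b_{0,s}\|_1=2\eta^2\|b_{0,s}\|_1 .
\]
By \eqref{e:FT}, integration against $|\Om|\,d\sigma$ over $S_v$ yields \eqref{e:L1}.

\emph{The $L_2$ estimate.} There are $O(\eta^{1-d})$ indices $v$. For each $\xi\neq0$, only $O(\eta^{2-d})$ of them satisfy $\Psi_v(\xi)\ne0$. By Plancherel's theorem,
\[
\|G_s\|_2^2\lc\eta^{3-2d}\max_v\Big\|\sum_jK_j^v*b_{j,s}\Big\|_2^2 .
\]
We have $b_{j,s}=p_\ell(f-f_\ell)\pi+\pi'(f-f_\ell)p_\ell$. So the sequence $(b_{j,s})_j$ is a signed sum of at most $4s$ sequences $(u_j)$ or $(u_j^*)$, where
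\[
u_j=p_{j-s}F_jp_{j-n}.
\]
Here $1\le n\le s$ is fixed, and either $F_j=f$ for all $j$ or $F_j=f_{j-s}$ for all $j$. Taking adjoints only conjugates $\Om$. With $\mu=\eta^{d-1}\|\Om\|_\infty$, it therefore suffices to show
\begin{equation}\label{e:TT}
\Big\|\sum_jK_j^v*u_j\Big\|_2^2\lc s\mu^2\lambda\|f\|_1 .
\end{equation}

Let $R_j=\{x:|\langle x,\theta_v\rangle|\le2^j,\ |x-\langle x,\theta_v\rangle\theta_v|\le2^j\eta\}$, and write $\widetilde K(x)=\overline{K(-x)}$. For $i\le j$,
\begin{equation}\label{e:ker}
|K_j^v|\lc\mu|R_j|^{-1}\chi_{R_j},\qquad|\widetilde K_j^v*K_i^v|\lc\mu^2|R_j|^{-1}\chi_{2R_j}.
\end{equation}
Given $x$, let $U$ be the union of the cubes of $\Q_{j-s}$ that meet $x+2R_j$. Since $2^{-s}\le\eta$, we have $|U|\lc|R_j|$. For $k\ge i-s$ we have $\E_k(p_kF_ip_k)=p_kf_kp_k$. Hence, for $1\le\nu\le s$, positivity and \eqref{e:g} give
\begin{equation}\label{e:avg}
\int_{x+2R_j}\ \sum_{i:\ i-\nu\le j-s}p_{i-\nu}F_ip_{i-\nu}\le\int_Ug\lc\lambda|R_j| .
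\end{equation}

Apply \eqref{e:holder} with $\alpha=2$, together with \eqref{e:ker} and the case $\nu=s$ of \eqref{e:avg}. After integrating in $x$ we find
\[
\|K_j^v*u_j\|_2^2\lc\mu\lambda\,\big\||K_j^v|*(p_{j-n}F_jp_{j-n})\big\|_1\lc\mu^2\lambda\,\varphi(p_{j-n}f).
\]
So, when the square in \eqref{e:TT} is expanded, the pairs with $|i-j|\le s$ contribute $O(s\mu^2\lambda\|f\|_1)$. The other pairs contribute at most
\[
2\sum_j\|u_j\|_1\Big\|\sum_{i<j-s}\widetilde K_j^v*K_i^v*u_i\Big\|_\infty .
\]
The last norm is $O(\mu^2\lambda)$. This follows from \eqref{e:holder} with $\alpha=\infty$ on $\R^d\times\Z$, from \eqref{e:ker}, and from \eqref{e:avg} with $\nu=s$ and $\nu=n$. Finally,
\[
\sum_j\|u_j\|_1\le\sum_j\varphi(p_{j-s}f)^{1/2}\varphi(p_{j-n}f)^{1/2}\le\|f\|_1 .
\]
This proves \eqref{e:TT}.
\end{proof}

\subsection{Completion of the proof}
Write $\Om=\sum_{m\ge0}\Om_m$. Here $\Om_0$ is the restriction of $\Om$ to $\{|\Om|\le\delta\}$, and for $m\ge1$, $\Om_m$ is its restriction to $\{2^{m-1}\delta<|\Om|\le2^m\delta\}$.

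For the kernel $\Om_m$ we use \eqref{e:dec} with $n=n_m:=4(d+4)(m+1)$. Let $B_s^m$ and $G_s^m$ be the functions that Lemma \ref{l:b} gives for $\Om_m$. Define
\begin{align*}
B&=\sum_m\Big(\sum_jK_j^{\Om_m}*a_{j,n_m}+\sum_{s>n_m}B_s^m\Big),\\
G&=\sum_m\sum_{s>n_m}\Big(G_s^m+\sum_jK_j^{\Om_m}*h_{j,s}\Big).
\end{align*}
Lemmas \ref{l:dec}--\ref{l:b} give
\begin{align*}
\|B\|_1&\lc\|f\|_1\sum_m(m+1)\|\Om_m\|_1\lc\|f\|_1\int|\Om|\log(e+|\Om|/\delta)\,d\sigma,\\
\|G\|_2&\lc(\lambda\|f\|_1)^{1/2}\sum_m2^m\delta\,(m+1)^{3/2}4^{-m}\lc\delta(\lambda\|f\|_1)^{1/2}.
\end{align*}
Let $B^J$ and $G^J$ be defined in the same way, with $j$ restricted to $|j|\le J$. By \eqref{e:loc} and \eqref{e:dec},
\[
\zeta\Big(\sum_{|j|\le J}K_j*(f-g)\Big)\zeta=\zeta(B^J+G^J)\zeta .
\]
For fixed $m$ and $s$ the sums in $j$ are finite, and our bounds are uniform in $J$. By dominated convergence, $B^J\to B$ in $L_1(\A)$ and $G^J\to G$ in $L_2(\A)$. Letting $J\to\infty$ proves Proposition \ref{p:key}. \qed

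\section{Proof of Theorem \ref{t:neg}}\label{s:neg}

From now on all functions are scalar. We denote by $\|T_\Om\|_{\rm w}$ and $\|M_\Om\|_{\rm w}$ the best constants in the weak type $(1,1)$ inequalities on $L^1\cap L^2(\R^d)$. The proof rests on the following construction.

\begin{proposition}\label{p:sum}
For every integer $\beta\ge1$ there are constants $C,c>0$ with the following property. For each integer $m\ge1$ there are bounded, compactly supported probability densities $F,\omega$ on $\R^3$, and numbers $\Lambda>0$ and $\delta\in[\exp(-2^{Cm}),1]$, such that:

\emph{(i)} $\omega$ is a finite convex combination of functions $\delta^{-3}\chi_Q$, where the $Q$ are cubes of side $\delta$ contained in $[-C,C]^3$;

\emph{(ii)} the functions $W_t(y)=\int F(y-t\theta)\,\omega(\theta)\,d\theta$ satisfy
\[
\int_2^{2^{m+1}}\big|\{y\in\R^3:W_t(y)>\Lambda t^\beta\}\big|\,t^{\beta-1}\,dt\ge\frac{cm}\Lambda .
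\]
\end{proposition}

\subsection{Kernels with large weak type constants}
Apply the proposition with $\beta=d-3$. Write $x=(y,u,t)\in\R^3\times\R^{d-4}\times\R$. If $d\ge5$, let $\mathfrak h$ take the values $\pm\delta^{4-d}$ on the two halves of the cube $[0,\delta]^{d-4}$, and vanish elsewhere. If $d=4$, there is no variable $u$ and $\mathfrak h=1$. Define
\[
K(y,u,t)=t^{-d}\,\omega(y/t)\,\mathfrak h(u/t),\qquad t>0,
\]
and extend $K$ to an odd function. It is homogeneous of degree $-d$. Let $\Om_m$ be its restriction to $\Sp$.

The central projection $\xi\mapsto(\xi,1)/|(\xi,1)|$ from $\R^{d-1}$ to the upper hemisphere has Jacobian $|(\xi,1)|^{-d}$. It therefore carries $(\omega\otimes\mathfrak h)\,d\xi$ to $\Om_m\,d\sigma$. By (i),
\begin{equation}\label{e:norms}
\|\Om_m\|_1=2,\qquad\|\Om_m\|_\infty\le C_d\delta^{1-d}\le\exp(2^{C'm}).
\end{equation}
If $d\ge5$, each function $\delta^{-3}\chi_Q\otimes\mathfrak h$ corresponds to a function on the sphere that has mean zero, is supported in a cap of radius $O(\delta)$, and is $O(\delta^{1-d})$. This is a bounded multiple of an $H^1$ atom, and so is its reflection. Hence
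\begin{equation}\label{e:H1}
\|\Om_m\|_{H^1(\Sp)}\lc1\qquad(d\ge5).
\end{equation}

Let $f_\eps(y,u,t)=F(y)\,\eps^{3-d}\chi_{[0,\eps]^{d-3}}(u,t)$ for $0<\eps<1$. Then $\|f_\eps\|_1=1$. On the half space $\{t>2\}$, $T_{\Om_m}f_\eps$ is the absolutely convergent convolution $K*f_\eps$. As $\eps\to0$, it converges there locally in $L^1$ to
\[
H(y,u,t)=\int K(y-y',u,t)F(y')\,dy'=t^{-\beta}\,W_t(y)\,\mathfrak h(u/t).
\]
For $\lambda=\Lambda\delta^{4-d}$, property (ii) gives
\[
|\{t>2,\ |H|>\lambda\}|=\int_2^\infty|\{W_t>\Lambda t^\beta\}|\,(\delta t)^{d-4}\,dt\ge\frac{cm}\lambda .
\]
By Fatou's lemma along an almost everywhere convergent subsequence, there is an $\eps$ with
\[
|\{t>2,\ |T_{\Om_m}f_\eps|>\lambda\}|\ge\frac{cm}{2\lambda}.
\]
On the support of $K$, the norm of a point is comparable to the modulus of its last coordinate. So for $t>2$ the convolution $K*f_\eps(y,u,t)$ only involves values $K(z)$ with $|z|$ comparable to $t$. Thus $|T_{\Om_m}f_\eps|\lc M_{\Om_m}f_\eps$ on $\{t>2\}$. We conclude that
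\begin{equation}\label{e:lower}
\|T_{\Om_m}\|_{\rm w}\gtrsim m,\qquad\|M_{\Om_m}\|_{\rm w}\gtrsim m .
\end{equation}

\subsection{Passage to a single kernel}
Let $\mathcal X$ be the Banach space of odd functions in $L^\Phi(\Sp)$ if $d=4$, and in $L^\Phi\cap H^1(\Sp)$ if $d\ge5$. It embeds continuously in $L^1$.

Since $\Phi(u)/u$ is nondecreasing and is $o(\log\log u)$, \eqref{e:norms} gives $\int\Phi(|\Om_m|)\,d\sigma=o(m)$. By convexity, the Luxemburg norm of $\Om_m$ is at most $1+\int\Phi(|\Om_m|)\,d\sigma$. Together with \eqref{e:H1}, this shows that $\|\Om_m\|_{\mathcal X}=o(m)$.

For integers $n\ge1$ consider the sets
\[
\{\Om\in\mathcal X:\|T_\Om\|_{\rm w}\le n\},\qquad\{\Om\in\mathcal X:\|M_\Om\|_{\rm w}\le n\}.
\]
They are closed. Indeed, $|M_\Om f-M_{\Om'}f|\le M_{\Om-\Om'}f$, so by the method of rotations both $T_\Om f$ and $M_\Om f$ depend continuously in $L^2$ on the odd kernel $\Om\in L^1$.

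Suppose that one of these sets contained a ball. The quasi-triangle inequality in $L^{1,\infty}$ would then bound the corresponding weak type constant by $C\|\Om\|_{\mathcal X}$ on all of $\mathcal X$. This contradicts \eqref{e:lower}. By Baire's theorem, a dense $G_\delta$ set of kernels $\Om\in\mathcal X$ satisfies $\|T_\Om\|_{\rm w}=\|M_\Om\|_{\rm w}=\infty$. \qed

\section{Proof of Proposition \ref{p:sum}}\label{s:sum}

In this section constants depend only on $\beta$, and $|\cdot|_\infty$ is the maximum norm.

\subsection{The construction}
Set
\[
D=9\beta,\qquad N=2^{m+1},\qquad V=N^D,\qquad L=N^{6\beta},\qquad\Delta=1/L .
\]
These parameters satisfy
\begin{equation}\label{e:par}
V^2\Delta^3=1,\qquad V\Delta^2\le1,\qquad2^{\beta m}L\le V,\qquad\Delta\le\eps_0:=\frac1{2N^2}.
\end{equation}
We use $n=mL$ scales. For $1\le i\le n$ put
\[
k(i)=\lceil i/L\rceil,\qquad h_i=2^{\beta k(i)},\qquad\rho_i=\Delta^{i-1}h_i^{-1/3}.
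\]
Each $k\in\{1,\dots,m\}$ equals $k(i)$ for exactly $L$ indices $i$. Let $\rho=\rho_{n+1}=\Delta\rho_n$ and $\delta=\rho/N$. Then
\begin{equation}\label{e:ratio}
2^{-\beta/3}\Delta\le\rho_{i+1}/\rho_i\le\Delta,\qquad1\le i\le n .
\end{equation}
Also $0\le\log(1/\delta)\lc m^2L$, so $\delta$ lies in the required range.

We choose the following \emph{parameters} independently at random. The number $t_i$ is uniform in $[2^{k(i)},2^{k(i)+1}]$. The $3\times D$ matrix $\Gamma_i$ has independent entries, uniform in $[0,1]$.

Given the parameters, let $a_i,b_i$ be uniform in $\{0,\dots,N-1\}^D$ and let $U,U'$ be uniform in $[0,1]^3$, all independent. Define $F$ and $\omega$ to be the densities of
\[
X=\sum_{i=1}^n\frac{\rho_i}N\Gamma_ia_i+\rho U,\qquad\Theta=\sum_{i=1}^n\frac{\rho_i}{Nt_i}\Gamma_ib_i+\delta U' .
\]
Both densities are bounded and compactly supported, and (i) holds for every choice of the parameters. The function $W_t$ is the density of
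\begin{equation}\label{e:S}
X+t\Theta=S_t+\rho U+t\delta U',\qquad S_t=\sum_{i=1}^n\frac{\rho_i}N\Gamma_i\Big(a_i+\frac t{t_i}b_i\Big).
\end{equation}
We fix $t\in[2,N]$ and prove matching bounds for the support and the $L^2$ norm of $W_t$.

\subsection{Estimate for the support}

\begin{lemma}\label{l:supp}
With probability at least $1/2$, we have $|\{W_t>0\}|\lc(Vt^\beta)^{-1}$.
\end{lemma}

\begin{proof}
Choose $k\in\{1,\dots,m\}$ with $2^k\le t\le2^{k+1}$. Each of the $L$ indices $i$ with $k(i)=k$ satisfies $|t-t_i|\le2^k\Delta$ with probability at least $\Delta$. So at least one of them does, with probability at least $1-(1-\Delta)^L>1/2$.

For such an $i$ we have $|t/t_i-1|\le\Delta$, and $t/t_l\le2$ for $l>i$. Also $t\delta\le\rho\le\Delta\rho_i$. By \eqref{e:ratio} and \eqref{e:S},
\[
X+t\Theta=\sum_{l<i}\frac{\rho_l}N\Gamma_l\Big(a_l+\frac t{t_l}b_l\Big)+\frac{\rho_i}N\Gamma_i(a_i+b_i)+O(\Delta\rho_i).
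\]
The first sum takes at most $V^{2(i-1)}$ values, and $a_i+b_i$ takes at most $2^DV$ values. Since $V^2\Delta^3=1$,
\[
|\{W_t>0\}|\lc V^{2i-1}(\Delta\rho_i)^3=(Vh_i)^{-1}\lc(Vt^\beta)^{-1}.\qedhere
\]
\end{proof}

\subsection{Estimate for the $L^2$ norm}
Let $a_i',b_i'$ be independent copies of $a_i,b_i$. Put
\[
Y_i=\frac1N\Big|(a_i-a_i')+\frac t{t_i}(b_i-b_i')\Big|_\infty,\qquad\gamma_i=\min\{1,2^{-k(i)}t\}^{D-2}.
\]
In the next lemma, probability refers to $t_i$ as well as to $a_i,a_i',b_i,b_i'$. The variables $Y_1,\dots,Y_n$ are then independent.

\begin{lemma}\label{l:ball}
For every $\eps>0$,
\begin{equation}\label{e:ball1}
\PP(Y_i\le\eps)\le(2\eps+1/N)^D .
\end{equation}
For $0<\eps\le\eps_0$,
\begin{equation}\label{e:ball2}
\PP(Y_i\le\eps)\le\Delta^3(1+C\gamma_iV\eps).
\end{equation}
\end{lemma}

\begin{proof}
Write $z=a_i-a_i'$, $z'=b_i-b_i'$ and $\kappa=t/t_i$. These are independent, and each value of $z$ or $z'$ has probability at most $N^{-D}$. Given $z'$ and $\kappa$, at most $(2N\eps+1)^D$ values of $z$ satisfy $|z+\kappa z'|_\infty\le N\eps$. This proves \eqref{e:ball1}.

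Now let $\eps\le\eps_0$, and suppose that $|z+\kappa z'|_\infty\le N\eps\le1/(2N)$. Since $\kappa\ge2/N$, either both of $z,z'$ vanish or neither does. The first case has probability $N^{-2D}=\Delta^3$.

In the second case, the integers
\[
z_\mu z'_\nu-z_\nu z'_\mu=(z_\mu+\kappa z'_\mu)z'_\nu-(z_\nu+\kappa z'_\nu)z'_\mu
\]
have modulus less than $1$, so they vanish. Thus $z=-pv$ and $z'=qv$ for some $v\in\Z^D\setminus\{0\}$ and integers $p\ne0$, $q\ge1$. We have
\begin{equation}\label{e:pq}
|v|_\infty\le N/q,\qquad|\kappa q-p|\le N\eps/|v|_\infty\le1/2 .
\end{equation}
In particular $p\ge1$ and $p/2\le\kappa q\le3p/2$. Let $\kappa_0=2^{-k(i)}t$, so that $\kappa_0/2\le\kappa\le\kappa_0$. Then
\[
\kappa_0q/3\le p\le2\kappa_0q,\qquad q\ge q_0:=\max\{1,1/(2\kappa_0)\}.
\]

Fix $(p,q,v)$. The corresponding pair $(z,z')$ has probability at most $\Delta^3$. By \eqref{e:pq}, $\log t_i$ must lie in an interval of length $O(N\eps/(p|v|_\infty))$, and the density of $\log t_i$ is at most $2$. For each $q$, the sum of $1/p$ over the admissible $p$ is $O(1)$. So the second case has probability
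\[
\lc\Delta^3N\eps\sum_{q\ge q_0}\ \sum_{0<|v|_\infty\le N/q}\frac1{|v|_\infty}\lc\Delta^3N\eps\sum_{q\ge q_0}\Big(\frac Nq\Big)^{D-1}\lc\Delta^3\gamma_iV\eps .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:energy}
The expectation over the parameters satisfies $\EE\|W_t\|_2^2\lc Vt^\beta$.
\end{lemma}

\begin{proof}
Let $S_t'$ be defined as $S_t$, with the same parameters and with $a_i',b_i'$ in place of $a_i,b_i$. Dropping the term $t\delta U'$ in \eqref{e:S} can only increase the $L^2$ norm of the density. The autocorrelation of the density of $\rho U$ is at most $\rho^{-3}\chi_{[-\rho,\rho]^3}$. Hence
\[
\EE\|W_t\|_2^2\le\rho^{-3}\,\PP(|S_t-S_t'|_\infty\le\rho),
\]
where the probability is over all the random variables.

Condition on everything except the matrices $\Gamma_i$. Then $S_t-S_t'$ is a linear combination of their columns, which are independent and uniform in $[0,1]^3$. The largest coefficient has modulus $Y=\max_i\rho_iY_i$. So the conditional probability is at most $\min\{1,(2\rho/Y)^3\}$, and
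\begin{equation}\label{e:int}
\EE\|W_t\|_2^2\le8\,\EE\big[\max\{Y,\rho\}^{-3}\big]=24\int_\rho^\infty\prod_{l=1}^n\PP\Big(Y_l\le\frac x{\rho_l}\Big)\frac{dx}{x^4}.
\end{equation}

The range $x\ge\rho_1$ contributes $O(h_1)$. For $\rho_{i+1}\le x\le\rho_i$, write $x=\rho_i\eps$ and bound the factors with $l>i$ by $1$. For $l<i$ we have $x/\rho_l\le\Delta^{i-l}\eps\le\eps_0$, so \eqref{e:ball2} applies. Since $V\Delta^2\le1$, the product $\prod_{\nu\ge2}(1+CV\Delta^\nu)$ is bounded. Also $\gamma_{i-1}\lc\gamma_i$ for $i\geq2$. Therefore, uniformly in $i$,
\[
\prod_{l<i}\PP(Y_l\le x/\rho_l)\lc\Delta^{3(i-1)}(1+\gamma_iV\Delta\eps).
\]
As $\Delta^{3(i-1)}\rho_i^{-3}=h_i$, this range contributes at most a constant times
\[
h_i\int_{2^{-\beta/3}\Delta}^1(1+\gamma_iV\Delta\eps)\,\PP(Y_i\le\eps)\,\frac{d\eps}{\eps^4}.
\]
By \eqref{e:ball1} and $D\geq9$, the part of the integral with $\eps\ge\eps_0$ is
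\[
\lc(1+\gamma_iV\Delta)\int_{\eps_0}^1(\eps^D+N^{-D})\frac{d\eps}{\eps^4}\lc1+\gamma_iV\Delta .
\]
By \eqref{e:ball2}, the part with $\eps\le\eps_0$ is
\[
\lc\Delta^3\int_{2^{-\beta/3}\Delta}^\infty(1+\gamma_iV\eps+V^2\Delta\eps^2)\frac{d\eps}{\eps^4}\lc1+\gamma_iV\Delta+V^2\Delta^3 .
\]
Recall that $V^2\Delta^3=1$ and $L\Delta=1$. Summing over $i$ in \eqref{e:int}, we obtain
\[
\EE\|W_t\|_2^2\lc\sum_{i=1}^nh_i(1+\gamma_iV\Delta)=\sum_{k=1}^m2^{\beta k}\big(L+V\min\{1,2^{-k}t\}^{D-2}\big).
\]
Since $D-2>\beta$, this is $O(2^{\beta m}L+Vt^\beta)$, which is $O(Vt^\beta)$ by \eqref{e:par}.
\end{proof}

\subsection{Completion of the proof}
Call $t\in[2,N]$ \emph{good} for a choice of the parameters if
\[
|\{W_t>0\}|\le C_0(Vt^\beta)^{-1}\qquad\text{and}\qquad\|W_t\|_2^2\le C_0Vt^\beta .
\]
By Lemmas \ref{l:supp} and \ref{l:energy} and Markov's inequality, there is a constant $C_0$ such that each $t$ is good with probability at least $1/4$. By Fubini's theorem, we can fix the parameters so that
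\begin{equation}\label{e:good}
\int_{\{t\text{ good}\}}\frac{dt}t\ge\frac{m\log2}4 .
\end{equation}
Set $\Lambda=V/(2C_0)$. If $t$ is good, the support bound shows that the integral of $W_t$ over $\{W_t\le\Lambda t^\beta\}$ is at most $1/2$. Since $\int W_t=1$, the Cauchy--Schwarz inequality gives
\[
|\{W_t>\Lambda t^\beta\}|\ge\frac1{4\|W_t\|_2^2}\ge\frac1{8C_0^2\Lambda t^\beta}.
\]
Multiply by $t^{\beta-1}$, integrate over the good $t$, and use \eqref{e:good}. This gives (ii) and completes the proof of Proposition \ref{p:sum}. \qed

\begin{thebibliography}{99}

\bibitem{Bho24} A. Bhojak, \emph{On sharpness of $L\log L$ criterion for weak type $(1,1)$ boundedness of rough operators}, C. R. Math. \textbf{362} (2024), 1205--1213.

\bibitem{CCP22} L. Cadilhac, J. M. Conde-Alonso and J. Parcet, \emph{Spectral multipliers in group algebras and noncommutative Calder\'on--Zygmund theory}, J. Math. Pures Appl. \textbf{163} (2022), 450--472.

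\bibitem{CZ56} A. P. Calder\'on and A. Zygmund, \emph{On singular integrals}, Amer. J. Math. \textbf{78} (1956), 289--309.

\bibitem{CL26} J. Cao and W. Li, \emph{Weak type $(1,1)$ estimates for noncommutative maximal truncated rough singular integrals}, arXiv:2610.33284.

\bibitem{CLW26} J. Cao, W. Li and L. Wu, \emph{Weak type $(1,1)$ estimates for noncommutative rough singular integrals}, arXiv:2610.15633.

\bibitem{CJ26} Y. Chen and Z. Ji, \emph{Hausdorff--Choquet angular spaces and weak-type $(1,1)$ bounds for rough maximal operators}, arXiv:2609.03785.

\bibitem{CR88} M. Christ and J. L. Rubio de Francia, \emph{Weak type $(1,1)$ bounds for rough operators. II}, Invent. Math. \textbf{93} (1988), 225--237.

\bibitem{Con79} W. C. Connett, \emph{Singular integrals near $L^1$}, Proc. Sympos. Pure Math. \textbf{35}, Part 1 (1979), 163--165.

\bibitem{Cuc71} I. Cuculescu, \emph{Martingales on von Neumann algebras}, J. Multivariate Anal. \textbf{1} (1971), 17--27.

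\bibitem{FK86} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986), 269--300.

\bibitem{Fef78} R. Fefferman, \emph{A theory of entropy in Fourier analysis}, Adv. Math. \textbf{30} (1978), 171--201.

\bibitem{GS99} L. Grafakos and A. Stefanov, \emph{Convolution Calder\'on--Zygmund singular integral operators with rough kernels}, in: Analysis of Divergence, Birkh\"auser, Boston, 1999, 119--143.

\bibitem{HLX23} G. Hong, X. Lai and B. Xu, \emph{Maximal singular integral operators acting on noncommutative $L_p$-spaces}, Math. Ann. \textbf{386} (2023), 375--414.

\bibitem{HWWX26} G. Hong, L. Wang, X. Wang and B. Xu, \emph{A noncommutative weak $L_1$-estimate for rough singular integrals}, arXiv:2610.25339.

\bibitem{Kei99} U. Keich, \emph{On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. \textbf{31} (1999), 213--221.

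\bibitem{Lai24} X. Lai, \emph{Noncommutative maximal operators with rough kernels}, Anal. PDE \textbf{17} (2024), 1439--1471.

\bibitem{Lai26} X. Lai, \emph{Weak type $(1,1)$ boundedness of noncommutative singular integral operators with rough kernels}, arXiv:2609.38671.

\bibitem{Mei07} T. Mei, \emph{Operator valued Hardy spaces}, Mem. Amer. Math. Soc. \textbf{188} (2007), no. 881.

\bibitem{Par09} J. Parcet, \emph{Pseudo-localization of singular integrals and noncommutative Calder\'on--Zygmund theory}, J. Funct. Anal. \textbf{256} (2009), 509--593.

\bibitem{RW79} F. Ricci and G. Weiss, \emph{A characterization of $H^1(\Sigma_{n-1})$}, Proc. Sympos. Pure Math. \textbf{35}, Part 1 (1979), 289--294.

\bibitem{See96} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. \textbf{9} (1996), 95--105.

\bibitem{SS96} P. Sj\"ogren and F. Soria, \emph{Weak type $(1,1)$ estimates for some integral operators related to rough maximal functions}, Israel J. Math. \textbf{95} (1996), 211--229.

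\bibitem{Stf01} A. Stefanov, \emph{Weak type estimates for certain Calder\'on--Zygmund singular integral operators}, Studia Math. \textbf{147} (2001), 1--13.

\bibitem{Ste93} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{SW69} E. M. Stein and N. J. Weiss, \emph{On the convergence of Poisson integrals}, Trans. Amer. Math. Soc. \textbf{140} (1969), 35--54.

\end{thebibliography}

\end{document}
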